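\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\def\BZ{{\mathbf Z}}
\def\BG{{\mathbf G}}
\def\BF{{\mathbf F}}
\def\CC{{\mathcal C}}
\def\CJ{{\mathcal J}}
\def\Ga{{\mathfrak a}}
\def\Gd{{\mathfrak d}}
\def\Gm{{\mathfrak m}}
\def\Gn{{\mathfrak n}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
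\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\begin{document}
\title{Automorphisms, gradings and blocks with abelian defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every block of a finite group with a non-trivial abelian
defect group admits a non-trivial grading. Rouquier predicted this as a
consequence of Brou\'e's conjecture. More precisely, the outer automorphism
groups of the block and of its Brauer correspondent have the same rank.
The proof uses neither an equivalence between these blocks nor the
classification of finite simple groups. It rests on a Brauer construction
for infinitesimal automorphisms, which shows that all obstructions to
lifting them are visible on the group algebra of the defect group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A grading on a finite dimensional algebra $A$ is an action of the
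multiplicative group. Up to graded Morita equivalence, only the induced
cocharacter of the outer automorphism group $\Out(A)$ matters. Rouquier
proved that the identity component of $\Out(A)$ is preserved by derived
equivalences (a result also due to Huisgen-Zimmermann and Saor\'{\i}n
\cite{HuiSa}) and by stable equivalences of Morita type between
self-injective algebras \cite[Th\'eor\`emes 4.6 and 4.15]{Rou2}.
Gradings can therefore be carried along such equivalences.

The application he had in view concerns a block $B$ of a finite group,
over an algebraically closed field $k$ of characteristic $p$, with an abelian
defect group $D\neq1$. The Brauer correspondent $B'$ inherits a grading from
the truncated polynomial algebra $kD$. Brou\'e's conjecture \cite{Bro}
asserts that $B$ and $B'$ are derived equivalent. It thus predicts that $B$
has a non-trivial grading \cite[\S 6.2.2]{Rou2}, although none is visible
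on the group. To our knowledge, such gradings had only been obtained from a
known equivalence or from an explicit description of the block. Examples are
blocks with cyclic or small defect groups
(\cite[Th\'eor\`eme 6.10]{Rou2}, \cite{Bog}, \cite{EaLi}) and blocks of
symmetric and general linear groups \cite{ChRou,BruKl}.

\smallskip
In this work we prove the prediction for all blocks with abelian defect
groups. Let $E$ be the inertial quotient of $B$ and let $r$ be the length of
the $kE$-module $k\otimes_\BZ D$. We show that $B$ has a $\BZ^r$-grading which
defines a maximal torus of $\Out(B)$, of dimension $r$, and for which a
symmetrizing form is homogeneous of non-zero degree (Theorem \ref{grading}).
In particular, $\Out(B)$ and $\Out(B')$ have the same rank.

The first step is infinitesimal. We construct a canonical morphism of
restricted Lie algebras
$$\beta:\HH^1(B)\to\Der(kD)^E,$$
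which is surjective with $p$-nilpotent kernel (Theorem \ref{lie}). This only
gives gradings modulo $p$: the automorphism group scheme of a block need not
be reduced, and a derivation need not be tangent to $\Aut(B)$. Our main task
is to control this phenomenon. An infinitesimal automorphism of $B$ gives rise
to one of $kD$, and we prove that the first can be lifted one step further
exactly when the second can (Theorem \ref{lifting}). We deduce that a
derivation $\delta$ of $B$ is integrable if and only if $\beta(\delta)$ is
integrable (Theorem \ref{integrable}).

\smallskip
The proofs go by induction through centralizers of $p$-elements, in the
spirit of Rouquier's local approach to Brou\'e's conjecture \cite{Rou1}.
That approach requires lifting a stable equivalence at each stage. No such
step occurs here, because we only need to show that certain cohomology
classes vanish. The new tool is a Brauer construction at a $p$-element $u$
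for automorphisms that do not fix $u$ (Lemma \ref{normal}). The part of an
obstruction that escapes all proper centralizers is made of $p$-th powers in
the centre of $B$. It is handled by means of a derivation with invertible
divergence (Proposition \ref{centre}).

The obstruction theory for derivations goes back to Gerstenhaber \cite{Ge}.
Integrability for finite dimensional algebras and blocks is studied in
\cite{FaGeMa,Li2,BrRu}. Constructing classes in Hochschild cohomology from
centralizers and by transfer is standard, see \cite{FlJaLe} and \cite{Li1}.
The divergence is, up to sign, the Batalin--Vilkovisky operator in degree one,
studied for group algebras in \cite{BeKeLi}. Central units that lift
elements of the defect group were used by Koshitani and K\"ulshammer
\cite{KoKu}.

We do not obtain an isomorphism between the identity components of
$\Out(B)$ and $\Out(B')$, and we do not decide whether the gradings can be
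chosen positive.

\section{Notations}

\subsection{Algebras}
The field $k$ is algebraically closed of characteristic $p>0$, and $\otimes$
stands for $\otimes_k$. Let $A$ be a finite dimensional $k$-algebra, with
centre $Z(A)$ and radical $J(A)$. We denote by $\Aut(A)$ the \emph{reduced}
algebraic group of automorphisms of $A$, by $\Int(A)$ the subgroup of inner
automorphisms and by $\Out(A)$ the quotient. The rank of an algebraic group is
the dimension of its maximal tori.

A derivation $\delta\in\Der(A)$ is \emph{integrable} if it lies in
$\Lie\Aut(A)$. Equivalently, there is a $k[[t]]$-algebra automorphism of
$A[[t]]$ of the form $\id+t\delta+\cdots$. The Lie algebra of $\Int(A)$
consists of the inner derivations, so $\Lie\Out(A)$ is a restricted subalgebra
of $\HH^1(A)$.

An element $x$ of a finite dimensional restricted Lie algebra is \emph{toral}
if $x^p=x$. For any $x$ and for $n$ large, the span of the $x^{p^i}$ with
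$i\ge n$ has a basis of toral elements. Hence a restricted Lie algebra with
no non-zero toral element is $p$-nilpotent.

A \emph{test ring} is a commutative local finite dimensional $k$-algebra $R$.
Its maximal ideal is denoted by $\Gm$. An \emph{infinitesimal automorphism}
of $A$ over $R$ is an $R$-algebra automorphism of $R\otimes A$ which is the
identity modulo $\Gm$. A \emph{small extension} is a surjection of test rings
$R'\to R$ with a one-dimensional kernel $k\iota$, the generator $\iota$ being
given. We then have $\Gm'\iota=0$.

\subsection{Group algebras}
A finite group $G$ acts on $kG$ by conjugation, and we identify $\HH^n(kG)$
with $H^n(G,kG)$. A derivation $\delta$ corresponds to the cocycle
$g\mapsto\delta(g)g^{-1}$. For $H\le G$, let $\pr_H:kG\to kH$ be the
projection along $G\setminus H$. It is a morphism of $kH$-bimodules, and we
use the same notation over a test ring. We put $\omega=\pr_1$, the usual
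symmetrizing form. For a $p$-subgroup $Q$, the Brauer homomorphism $\Br_Q$ is
the restriction of $\pr_{C_G(Q)}$ to $(kG)^Q$. We write $\Br_u$ for
$\Br_{\langle u\rangle}$.

\subsection{Blocks}
Throughout, $B=kGb$ is a block with an \emph{abelian} defect group $D$.
We extend derivations of $B$ by zero, and automorphisms by the identity, on
$kG(1-b)$. Fix a maximal $b$-Brauer pair $(D,e_D)$. For $Q\le D$, let $e_Q$ be
the block idempotent of $kC_G(Q)$ with $(Q,e_Q)\le(D,e_D)$. For $u\in D$, put
$e_u=e_{\langle u\rangle}$ and $B_u=kC_G(u)e_u$. We set
$$N=N_G(D,e_D),\qquad E=N/C_G(D),\qquad Z=O_p(Z(G)).$$
We use the following standard facts \cite{AlBr,Li3}.

\begin{itemize}
\item[(B1)] The group $E$ has order prime to $p$. We have $Z\le D$ and
$b\in\Tr_D^G(B^D)$. The support of $b$ consists of $p$-regular elements.
\item[(B2)] For $u\in D$, the pair $(D,e_D)$ is a maximal Brauer pair of
$B_u$. Its subpair at $Q\le D$ is $(Q,e_{Q\langle u\rangle})$, and the
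inertial quotient of $B_u$ is $C_E(u)$.
\item[(B3)] Let $u'$ be a $p$-element of $G$ and $e$ a block idempotent of
$kC_G(u')$ with $\Br_{u'}(b)e\neq0$. Then $(u',e)$ is conjugate to $(u,e_u)$
for some $u\in D$. If $u,u'\in D$ and ${}^g(u',e_{u'})=(u,e_u)$, then
$g\in C_G(u)N$.
\item[(B4)] If $Z=D$, then $B$ has a unique simple module and $y\mapsto yb$
is an isomorphism $kD\to Z(B)$. This applies in particular to $kC_G(D)e_D$.
\item[(B5)] There is an idempotent $i\in B^D$ (a source idempotent) with
$0\neq\Br_Q(i)\in kC_G(Q)e_Q$ for all $Q\le D$.
\end{itemize}

Write $b=\Tr_D^G(y)$. For $x\in H^n(G,B)$ we have $x=\Tr_D^G(y\Res_Dx)$. So
$\Res_D$ is injective on $H^n(G,B)=\HH^n(B)$.

\section{Hochschild cohomology of blocks}

\subsection{Passage to centralizers}
We call $u\in D$ \emph{admissible} if $u\notin Z$ and $u^p\in Z$. Admissible
elements exist unless $Z=D$, and their centralizers are proper subgroups of
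$G$. All inductions on blocks below are on $|G|$.

Let $u$ be admissible, $C=C_G(u)$ and $x\in H^n(G,B)$. We put
$$\rho_u(x)=\pr_C(\Res_Cx)\in H^n(C,kC)
\quad\text{and}\quad x_u=e_u\rho_u(x)\in \HH^n(B_u).$$
In degree one, $\rho_u$ sends the class of a derivation $\delta$ to the class
of $\pr_C\circ\,\delta|_{kC}$.

A \emph{chain} for $B$ is the empty sequence if $Z=D$. Otherwise it is an
admissible element $u$ followed by a chain for $B_u$. A chain defines
linear maps
$$\beta:\HH^n(B)\to H^n(D,k)\otimes kD=\HH^n(kD).$$
If $Z=D$, then $\Res_Dx$ lies in $(H^n(D,k)\otimes B)^G=H^n(D,k)\otimes Z(B)$,
and we put $\beta(x)=\Res_Dx$, using (B4). Otherwise we put
$\beta(x)=\beta(x_u)$, where $u$ is the first term of the chain.

In degree zero, $\beta$ is the algebra homomorphism given by
$\beta(x)e_D=\Br_D(x)e_D$, for any choice of chain. The results of this
section hold for every chain.

\subsection{Transfers}
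We say that $a\in B^D$ is \emph{adapted} if $\Br_Q(a)\in kC_G(Q)e_Q$ for all
$Q\le D$. Put $\tau=\Tr_D^{C_G(D)}$ and define $\bar a\in kD$ by
$\bar ae_D=\tau(\Br_D(a))$. The $N$-conjugates of an adapted element are
adapted, and $a\mapsto\bar a$ is $N$-equivariant. By (B2), $\Br_u(a)$ is
adapted for $B_u$, and it has the same image $\bar a$.

Given $\varphi\in\Hom(D,k)$, we write $\varphi\otimes a$ for the class of
$d\mapsto\varphi(d)a$ in $H^1(D,B)$.

\begin{lemma}
\label{transfer}
Every element of $kD$ is of the form $\bar a$ with $a$ adapted. For $a$
adapted and $\varphi\in\Hom(D,k)$, we have
$$\beta(\Tr_D^G(a))=\sum_{w\in E}w(\bar a)\quad\text{and}\quad
\beta(\Tr_D^G(\varphi\otimes a))=\sum_{w\in E}w(\varphi\otimes\bar a).$$
\end{lemma}

\begin{proof}
Let $i$ be as in (B5) and $j=\Br_D(i)$. By (B4), $j$ generates $kC_G(D)e_D$
as a two-sided ideal. The map $\tau$ vanishes on commutators, and its image
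on this block is $kDe_D$. So every element of $kDe_D$ is of the form
$\tau(jyj)$ with $y\in kC_G(D)$. The element $a=iyi$ is adapted, and the first
assertion follows.

The first formula results from
$\Br_D\circ\Tr_D^G=\Tr_D^{N_G(D)}\circ\Br_D$.

Put $x=\Tr_D^G(\varphi\otimes a)$. If $Z=D$, then $E=1$ and
$\Res_Dx=\varphi\otimes\Tr_D^G(a)$, as required. Otherwise let $u$ be the
first term of the chain and $C=C_G(u)$. The Mackey formula gives
$$x_u=\sum_{g\in[C\backslash G/D]}\Tr_{P_g}^C({}^g\varphi\otimes a_g),
\quad\text{where } P_g=C\cap{}^gD \text{ and } a_g=e_u\pr_C({}^ga).$$

Suppose $u\notin{}^gD$. Since $Z\le P_g$, the group $P_g$ has index $p$ in the
abelian group $P_g\langle u\rangle$, which fixes $a_g$. The transfer of
${}^g\varphi$ to $P_g\langle u\rangle$ is $d\mapsto{}^g\varphi(d^p)$. It
vanishes on $P_g$. As $u^p$ is central in $G$, its value at $u$ is
$\varphi(u^p)=p\varphi(u)=0$. So the term indexed by $g$ is zero.

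Suppose $u'=g^{-1}ug\in D$. Then $a_g=e_u\,{}^g\Br_{u'}(a)$. If this is not
zero, then ${}^g(u',e_{u'})=(u,e_u)$ and $g\in CN$ by (B3). Therefore
$$x_u=\sum_{g\in[C_N(u)\backslash N]}
\Tr_D^C\bigl({}^g\varphi\otimes\Br_u({}^ga)\bigr).$$
We conclude by induction, since $B_u$ has inertial quotient $C_E(u)$.
\end{proof}

\subsection{Divergence}
Let $\delta\in\Der(B)$. The form $\omega\circ\delta$ vanishes on commutators.
So there is a unique $\dv\delta\in Z(B)$ such that
$\omega(\delta(y))=\omega(y\dv\delta)$ for all $y$. It is zero when $\delta$
is inner. For $x\in Z(B)$, the identity
$x\delta(y)=\delta(xy)-\delta(x)y$ gives
\begin{equation}
\label{bv}
\dv(x\delta)=x\dv\delta-\delta(x).
\end{equation}
For the algebra $kD$, the derivation $\varphi\otimes v$ with $v\in D$ sends
$d$ to $\varphi(d)vd$, and $\dv(\varphi\otimes v)=-\varphi(v)v$.

\begin{lemma}
\label{div}
We have $(\dv\delta)_u=\dv(\delta_u)$ for $u$ admissible, and
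$\beta(\dv\delta)=\dv\beta(\delta)$.
\end{lemma}

\begin{proof}
The first equality is obtained by restricting $\omega\circ\delta$ to
$kC_G(u)$. It reduces the second one to the case $Z=D$.

For $h\in C_G(g)$, let $\varphi_g(h)$ be the coefficient of $g$ in
$\delta(h)h^{-1}$. Then $\varphi_g:C_G(g)\to k$ is a homomorphism, and the
coefficient of $g$ in $\dv\delta$ is $\omega(\delta(g^{-1}))=-\varphi_g(g)$.
Take $g=ds$ with $d\in D$ and $s$ a $p$-regular element. Then
$\varphi_g(g)=\varphi_g(d)$. Write
$\beta(\delta)=\sum_{v\in D}\psi_v\otimes v$, so that
$\delta(d)d^{-1}=\sum_v\psi_v(d)vb$. By (B1), $\varphi_g(d)$ is $\psi_d(d)$
times the coefficient of $s$ in $b$. Since $\dv\delta\in kDb$, we obtain
$\dv\delta=-\sum_d\psi_d(d)db$.
\end{proof}

\subsection{The centre}
Let $\CJ$ be the ideal of those $x\in Z(B)$ such that $x_u=0$ for all
admissible $u$. Let $\CC$ be the subalgebra of $Z(B)$ spanned by the $zy^p$
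with $z\in Z$ and $y\in Z(B)$.

\begin{prop}
\label{centre}
\begin{itemize}
\item[(i)] If $Z\neq D$, then $\CJ^2=0$ and $\CJ\cap\CC=0$.
\item[(ii)] The restriction of $\beta$ to $\CC$ is injective.
\item[(iii)] If $u$ is admissible, there is $c\in Z(B)$ with $c^p=u^pb$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Choose $\varphi\in\Hom(D/Z,k)$ and $v\in D$ with $\varphi(v)\neq0$. Choose
$a$ adapted with $\bar a=v$, and let $\delta$ be a derivation of $B$ in the
class $\Tr_D^G(\varphi\otimes a)$. By the Mackey formula this class restricts
to zero on $Z$. As $Z$ acts trivially on $B$, this means that $\delta(Z)=0$.
It follows that $\delta(\CC)=0$. By Lemmas \ref{transfer} and \ref{div},
$$\beta(\dv\delta)=-\varphi(v)\sum_{w\in E}w(v).$$
This element has non-zero augmentation. Since $Z(B)$ is local, $\dv\delta$
is invertible.

Let $x\in\CJ$. By (B3), we have $\Br_{u'}(x)=0$ for every $p$-element
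$u'\notin Z$ with $u'^p\in Z$. So $Z$ is a Sylow $p$-subgroup of $C_G(g)$ for
every $g$ in the support of $x$, and $x=\Tr_Z^G(y)$ for some $y$. The class of
$x\delta$ is then $\Tr_Z^G(y\Res_Z\delta)=0$. Formula \eqref{bv} gives
$$\delta(x)=x\dv\delta\quad\text{for all }x\in\CJ.$$
If $x\in\CJ\cap\CC$, the left hand side is zero, hence $x=0$. If $x,x'\in\CJ$,
we apply the formula to $x$, $x'$ and $xx'$ and obtain
$xx'\dv\delta=2xx'\dv\delta$. Hence $xx'=0$.

(ii) This is clear if $Z=D$. Otherwise let $x\in\CC$ with $\beta(x)=0$. For
$u$ admissible, $x_u$ lies in the corresponding subalgebra of $Z(B_u)$ and
$\beta(x_u)=0$. By induction $x_u=0$. So $x\in\CJ\cap\CC=0$.

(iii) We have $D=C_D(E)\times[D,E]$ and $u^p\in C_D(E)$. Hence $u^p=v^p$ for
some $v\in C_D(E)$. Lemma \ref{transfer} provides $c\in Z(B)$ with
$\beta(c)=v$. The element $c^p-u^pb$ of $\CC$ is killed by $\beta$, so it is
zero.
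\end{proof}

\section{The Brauer construction for automorphisms}

\subsection{Obstructions}
\subsubsection{}
Let $\sigma$ be an infinitesimal automorphism of $B$ over $R$ and let
$R'\to R$ be a small extension. Choose lifts $s(g)\in R'G$ of the $\sigma(g)$,
$g\in G$, and write
$$s(g)s(h)=(1+\iota\,o(g,h))\,s(gh).$$
Then $o$ is a $2$-cocycle with values in $kG$. Its class $o(\sigma)$ is
independent of the lifts, and it lies in $H^2(G,B)$. It vanishes if and only
if $\sigma$ lifts to $R'$. It does not change when $\sigma$ is composed with
conjugation by an element of $1+\Gm G$. We call the classes obtained in this
way \emph{obstruction classes}.

\subsubsection{}
Write $Z=\prod_i\langle z_i\rangle$ with $z_i$ of order $q_i>1$. Let
$\xi_i\in H^2(Z,k)$ be the class of the cocycle that records the carry when
exponents of $z_i$ are added modulo $q_i$. The element $\sigma(z_i)$ is
central. So it has a lift $s_i=s_ib+z_i(1-b)$ with $s_ib\in R'\otimes Z(B)$.
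Write $s_i^{q_i}=1+\iota y_i$. The lifts
$s(\prod z_i^{n_i})=\prod s_i^{n_i}$, for $0\le n_i<q_i$, give
\begin{equation}
\label{central}
\Res_Zo(\sigma)=\sum_i\xi_i\otimes y_i.
\end{equation}
The $q_i$-th power map is additive on $R'\otimes Z(B)$. Therefore $y_i$ is a
linear combination of $q_i$-th powers of elements of $Z(B)$. In particular,
$y_i\in\CC$.

\subsection{Normal form}
In this subsection $u$ is admissible, $z=u^p$ and $C=C_G(u)$. Conjugation by
$u$ permutes $G\setminus C$ in orbits of length $p$.

\begin{lemma}
\label{normal}
Let $\sigma$ be an infinitesimal automorphism of $B$ over $R$. After composing
$\sigma$ with conjugation by an element of $1+\Gm G$, we have
$$\sigma(u)=\theta v,\quad\text{with }\theta\in Z(RG),\quad v\in Z(RC),\quad
v\equiv u \bmod\Gm,\quad v^p=z.$$
The map $\sigma_C=\pr_C\circ\,\sigma|_{RC}$ is then an infinitesimal
automorphism of $kC$. When $R=k[t]/(t^2)$, we may take $\theta=1$.
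\end{lemma}

\begin{proof}
By Proposition \ref{centre}(iii), there is a unit $c$ of $Z(B)$ with $c^p=zb$.
Put $\theta=\sigma(c)c^{-1}+(1-b)$. This is a central element, congruent to
$1$ modulo $\Gm$, such that $\theta^p=\sigma(z)z^{-1}$. When $R=k[t]/(t^2)$,
we have $\theta^p=1$ and we replace $\theta$ by $1$. The element
$\hat u=\sigma(u)\theta^{-1}$ satisfies $\hat u\equiv u$ and $\hat u^p=z$.

We conjugate $\hat u$ into $RC$ by successive approximations. Suppose that
$\hat u=v+f$ with $v\in RC$, $f\in\Gm^n[G\setminus C]$ and $n\ge1$. The
component of $\hat u^p=z$ on $G\setminus C$ gives
$$\sum_{i=0}^{p-1}u^ifu^{-i}\equiv0\pmod{\Gm^{n+1}}.$$
All orbits of $u$ on $G\setminus C$ have length $p$. Hence
$f\equiv uf'-f'u$ for some $f'\in\Gm^n[G\setminus C]$, and
$(1+f')\hat u(1+f')^{-1}\equiv v$ modulo $\Gm^{n+1}$. After finitely many
steps we have $\hat u=v\in RC$.

Let $\gamma$ be conjugation by $v$ on $RG$. As $\gamma^p=1$, it defines an
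action of $\Gamma=\BZ/p$, which preserves $RC$ and $R[G\setminus C]$. The
$R\Gamma$-module $R[G\setminus C]$ is free, because it is free over $R$ and
its reduction modulo $\Gm$ is free over $k\Gamma$. On the other hand, $\sigma$
intertwines conjugation by $u$ with $\gamma$. So the $R\Gamma$-module $RG$ is
the direct sum of $|C|$ copies of the trivial module $R$ and of a free module
of rank $|G\setminus C|/p$. By the Krull--Schmidt theorem, $\Gamma$ acts
trivially on $RC$. Thus $v\in Z(RC)$.

Put $T=1+\gamma+\cdots+\gamma^{p-1}$. We now have $T(RC)=0$ and
$(RG)^\gamma=RC\oplus T(RG)$, where $T(RG)\subset R[G\setminus C]$ is an ideal
of $(RG)^\gamma$. So $\pr_C:(RG)^\gamma\to RC$ is an algebra homomorphism.
Since $\sigma(RC)\subset(RG)^\gamma$, the map $\sigma_C$ is an algebra
homomorphism. It is the identity modulo $\Gm$, hence an automorphism.
\end{proof}

We denote by $\sigma_u$ the restriction of $\sigma_C$ to $R\otimes B_u$. It is
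defined in terms of some choices, and what follows holds for any such choice.

\begin{lemma}
\label{natural}
Let $x$ be an element of $\HH^1(B)$ or an obstruction class. Then $\Res_Cx$ is
represented by a cocycle with values in $B^{\langle u\rangle}$. Moreover,
$o(\sigma)_u=o(\sigma_u)$.
\end{lemma}

\begin{proof}
It is enough to find a cocycle with values in $(kG)^{\langle u\rangle}$, since
we can then multiply it by $b$.

Let $x\in\HH^1(B)$. By Lemma \ref{normal} for $R=k[t]/(t^2)$, the class $x$
contains a derivation $\delta$ of $kG$ with $\delta(u)\in Z(kC)$. Applying
$\delta$ to $uh=hu$ shows that $\delta(h)$ commutes with $u$ for $h\in C$.

Now let $x=o(\sigma)$, with $\sigma$ as in Lemma \ref{normal}. The
$k\Gamma$-module $\Gm[G\setminus C]$ is free. So for $h\in C$ we can write
$$\sigma(h)=\sigma_C(h)+T(f_h)\quad\text{with }f_h\in\Gm[G\setminus C].$$
Lift $v$ to $v'\in Z(R'C)$, let $\gamma'$ be conjugation by $v'$ and put
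$T'=\sum_{i=0}^{p-1}\gamma'^i$. We have $v'^p\in z+\iota kC$, hence
$\gamma'^p=1$ on $\Gm'G$. Choose lifts $s_C(h)\in R'C$ of $\sigma_C(h)$ and
$f'_h\in\Gm'G$ of $f_h$. Then
$$s(h)=s_C(h)+T'(f'_h)$$
is a lift of $\sigma(h)$ fixed by $\gamma'$. As $\gamma'$ acts on $\iota kG$ by
conjugation by $u$, the resulting cocycle $o$ on $C$ has its values in
$(kG)^{\langle u\rangle}$.

We have $\pr_C\circ\gamma'=\pr_C$, hence $\pr_C\circ T'=0$. Moreover
$T'(f)y=T'(fy)$ and $yT'(f)=T'(yf)$ when $y$ is fixed by $\gamma'$. Therefore
$\pr_C(s(g)s(h))=s_C(g)s_C(h)$ for $g,h\in C$. Applying $\pr_C$ to
$s(g)s(h)=s(gh)+\iota\,o(g,h)gh$, we find that $\pr_C\circ\,o$ is the
obstruction cocycle of $\sigma_C$. It remains to multiply by $e_u$.
\end{proof}

Iterating $\sigma\mapsto\sigma_u$ along a chain gives an infinitesimal
automorphism of $kC_G(D)e_D$. Its restriction to the centre is an
infinitesimal automorphism $\sigma_D$ of $kD$. Lemma \ref{natural}, together
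with \eqref{central} at the last stage, shows that
\begin{equation}
\label{top}
\beta(o(\sigma))=o(\sigma_D).
\end{equation}
If $R=k[t]/(t^n)$ with $n\ge2$, the construction also shows that
\begin{equation}
\label{tangent}
\sigma\equiv\id+t\delta \pmod{t^2}\quad\Longrightarrow\quad
\sigma_D\equiv\id+t\beta(\delta)\pmod{t^2}.
\end{equation}

\subsection{Independence and detection}
For $a$ adapted with $\bar a=1$, define $\lambda_a:B\to kD$ by
$$\lambda_a(y)e_D=\tau\bigl(\pr_{C_G(D)}(ay)e_D\bigr).$$
This map is $D$-equivariant, with $D$ acting trivially on $kD$. It agrees with
$\beta$ on $Z(B)$.

\begin{prop}
\label{canonical}
Let $x$ be an element of $\HH^1(B)$ or an obstruction class. Then
$\beta(x)=\lambda_a(\Res_Dx)$. In particular, $\beta(x)$ does not depend on
the chain and it is fixed by $E$.
\end{prop}

\begin{proof}
If $Z=D$, the formula holds because $\Res_Dx$ has coefficients in $Z(B)$.
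Otherwise let $u$ be the first term of the chain. For
$y\in B^{\langle u\rangle}$ we have
$\pr_{C_G(u)}(ay)=\Br_u(a)e_u\Br_u(y)$. By Lemma \ref{natural}, this gives
$$\lambda_a(\Res_Dx)=\lambda_{\Br_u(a)}(\Res_Dx_u).$$
By the same lemma, $x_u$ is again of degree one or an obstruction class. The
formula follows by induction.

Its left hand side does not involve $a$, and its right hand side does not
involve the chain. For $g\in N$ we thus have
${}^g\beta(x)=\lambda_{{}^ga}(\Res_Dx)=\beta(x)$.
\end{proof}

In particular, for these classes, $\beta(x_u)=\beta(x)$ holds for
\emph{every} admissible $u$.

\begin{lemma}
\label{detect}
Let $x$ be an element of $\HH^1(B)$ or an obstruction class. If $\Res_Zx=0$
and $x_u=0$ for all admissible $u$, then $x=0$.
\end{lemma}

\begin{proof}
Let $u$ be admissible. By Lemma \ref{natural}, we have
$\rho_u(x)=\Br_u(b)\rho_u(x)$. Let $e$ be a block idempotent of $kC_G(u)$ with
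$\Br_u(b)e\neq0$. By (B3), $(u,e)={}^g(u',e_{u'})$ for some $g\in G$ and some
admissible $u'$. So $e\rho_u(x)={}^g(x_{u'})=0$. Hence $\rho_u(x)=0$.

It suffices to show that $\Res_Dx=0$. We decompose $kG$ according to the
$D$-orbits on $G$. By Shapiro's lemma, we must check that for $g\in G$ and
$P=C_D(g)$, the coefficient of $g$ in $\Res_Px$ is zero in $H^*(P,k)$. If
$P=Z$, this holds by assumption. Otherwise $P$ contains an admissible element
$u$. Then $C_G(u)$ contains $g$ and $P$, and the class in question is the
coefficient of $g$ in $\Res_P\rho_u(x)=0$.
\end{proof}

\subsection{Derivations}

\begin{thm}
\label{lie}
The map $\beta:\HH^1(B)\to\Der(kD)^E$ is a surjective morphism of restricted
Lie algebras. Its kernel is $p$-nilpotent.
\end{thm}

\begin{proof}
The image of $\beta$ is $\Der(kD)^E$, by Proposition \ref{canonical} and
Lemma \ref{transfer}. When $Z=D$, the map $\beta$ is the restriction of
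derivations to the centre. It is then an injective morphism of restricted Lie
algebras. We now assume $Z\neq D$ and proceed by induction.

\smallskip
Let $u$ be admissible, $C=C_G(u)$ and $\Delta=\ad(u)$, acting on $kG$. Then
$$\ker\Delta=kC\oplus\Delta^{p-1}(kG)\quad\text{and}\quad\pr_C\circ\Delta=0.$$
As in the proof of Lemma \ref{natural}, each class in $\HH^1(B)$ contains a
derivation $\delta$ of $kG$ with $y=\delta(u)\in Z(kC)$, and then
$\delta(kC)\subset\ker\Delta$. Put $\bar\delta=\pr_C\circ\,\delta|_{kC}$. Thus
$\delta-\bar\delta$ maps $kC$ into $\Delta^{p-1}(kG)$. The operator
$[\delta,\Delta]=\ad(y)$ commutes with $\Delta$, so
$$\delta\Delta^j=\Delta^j\delta+j\Delta^{j-1}\ad(y).$$
It follows that $\delta$ maps $\Delta^j(kG)$ into $\Delta^{j-1}(kG)$. Since
$\pr_C\circ\ad(y)=0$, it also maps $\Delta(kG)$ into $\ker\pr_C$. So a product
of at most $p-1$ such derivations maps $\Delta^{p-1}(kG)$ into $\ker\pr_C$.
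Consequently,
$$\pr_C\circ\,\delta_n\cdots\delta_1|_{kC}=\bar\delta_n\cdots\bar\delta_1
\quad\text{for }n\le p.$$
The cases $n=2$ and $n=p$ show that $\rho_u$ preserves brackets and $p$-th
powers. So do the maps $x\mapsto x_u$ and $\beta$.

\smallskip
Let $\delta$ be a derivation of $B$ whose class is toral and lies in
$\ker\beta$. By induction, $\delta_u=0$ for all admissible $u$. It follows
that $\delta(z)\in\CJ$ for $z\in Z$. Moreover $\dv\delta\in\CJ$ by
Lemma \ref{div}. Recall that $\CJ^2=0$ (Proposition \ref{centre}).

Let $x\in\CJ$. The derivation $x\delta$ vanishes on $Z$, and
$(x\delta)_u=x_u\delta_u=0$ by Lemma \ref{natural}. By Lemma \ref{detect} it
is inner. Now \eqref{bv} gives $\delta(x)=x\dv\delta=0$. We deduce that
$\delta^2(z)=0$ for $z\in Z$. Since $\delta^p-\delta$ is inner, we get
$\delta(z)=\delta^p(z)=0$. By Lemma \ref{detect} again, $\delta$ is inner.
So $\ker\beta$ has no non-zero toral element.
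\end{proof}

\subsection{Lifting}

\begin{thm}
\label{lifting}
An obstruction class $x$ of $B$ with $\beta(x)=0$ is zero. Equivalently, an
infinitesimal automorphism $\sigma$ of $B$ lifts along a small extension if
and only if the automorphism $\sigma_D$ of $kD$ does.
\end{thm}

\begin{proof}
The two statements are equivalent by \eqref{top}. Let $x$ be an obstruction
class with $\beta(x)=0$. For $u$ admissible, $x_u$ is an obstruction class of
$B_u$ with $\beta(x_u)=0$. So $x_u=0$ by induction.

By \eqref{central}, we have $\Res_Zx\in H^2(Z,k)\otimes\CC$. Proposition
\ref{canonical} gives
$$(\id\otimes\beta)(\Res_Zx)=\lambda_a(\Res_Zx)=\Res_Z\beta(x)=0.$$
As $\beta$ is injective on $\CC$ (Proposition \ref{centre}), we obtain
$\Res_Zx=0$. Lemma \ref{detect} shows that $x=0$.
\end{proof}

\section{Gradings}

\subsection{The algebra of the defect group}
\label{local}
\subsubsection{}
Since $|E|$ is prime to $p$, there is an $E$-stable decomposition
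$D=\prod_qD_q$, where $q$ runs over the powers $p,p^2,\ldots$ and $D_q$ is a
product of cyclic groups of order $q$ \cite[Theorem 5.2.2]{Go}. Choose a basis
$(d_i)$ of $D$ which is a union of bases of the $D_q$, and let $q_i$ be the
order of $d_i$. Let $D^q$ be the group of $q$-th powers in $D$.

The ideal $I_q=\{y\in kD\mid y^q=0\}$ is the kernel of the linear map
$kD\to k[D^q]$ that sends $d$ to $d^q$. In
$\Der(kD)=\bigoplus_q\Hom(D_q,k)\otimes kD$, we consider the $kE$-submodule
$$\Gd=\bigoplus_q\Hom(D_q,k)\otimes I_q
=\{\delta\mid\delta(d_i)^{q_i}=0\text{ for all }i\}.$$

\begin{lemma}
\label{kD}
\begin{itemize}
\item[(i)] If $\id+t\delta+\cdots$ is an automorphism of $kD$ over
$k[t]/(t^n)$ with $n>|D|$, then $\delta\in\Gd$. The integrable derivations of
$kD$ are exactly the elements of $\Gd$.
\item[(ii)] The obstruction classes of $kD$ lie in a $kE$-submodule of
$\HH^2(kD)$ isomorphic to $\Der(kD)/\Gd$.
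\end{itemize}
\end{lemma}

\begin{proof}
(i) The coefficient of $t^{q_i}$ in $(d_i+t\delta(d_i)+\cdots)^{q_i}=1$ is
$\delta(d_i)^{q_i}$. Conversely, if $\delta\in\Gd$, then
$d_i\mapsto d_i+t\delta(d_i)$ defines an automorphism of $kD[[t]]$.

(ii) We apply \eqref{central} with $G=D$. The $\xi_i$ with $q_i=q$ span the
subspace $\Ext^1_\BZ(D_q,k)$ of $H^2(D,k)$. So the obstruction classes lie in
$\bigoplus_q\Ext^1_\BZ(D_q,k)\otimes k[D^q]$. We have
$k[D^q]\simeq kD/I_q$. The space $\Ext^1_\BZ(D_q,k)$ is naturally isomorphic
to $\Hom(\Omega,k)$, where $\Omega$ is the $p$-torsion subgroup of $D_q$.
Finally, $d\mapsto d^{q/p}$ identifies $D_q/D_q^p$ with $\Omega$. All these
isomorphisms are $E$-equivariant.
\end{proof}

\subsubsection{}
We refine the grading of \cite[\S 6.2.1]{Rou2}. Let $V_q$ be an $E$-stable
complement of $J(kD_q)^2$ in $J(kD_q)$ and put $V=\bigoplus_qV_q$. Then
$V\simeq k\otimes_\BZ D$, and $kD$ is the quotient of the symmetric algebra of
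$V$ by the $v^q$ with $v\in V_q$. Decompose each $V_q$ into simple
$kE$-modules. This gives $V=W_1\oplus\cdots\oplus W_r$.

We grade $kD$ by $\BZ^r$, placing $W_j$ in the degree given by the $j$-th
basis vector. For any $\BZ^r$-graded algebra, the $j$-th \emph{Euler
derivation} multiplies a homogeneous element by the $j$-th coordinate of its
degree. The Euler derivations $\partial_1,\ldots,\partial_r$ of $kD$ are
linearly independent commuting toral elements of $\Gd^E$.

An element of $\Gd$ preserves $J(kD)$. It also preserves the filtration of
$J(kD)/J(kD)^2\simeq V$ by the subspaces $\bigoplus_{q'\le q}V_{q'}$, which
are the images of the $I_q$. We obtain a morphism of restricted Lie algebras
\begin{equation}
\label{levi}
\Gd^E\to\prod_q\End_{kE}(V_q)
\end{equation}
whose kernel consists of nilpotent derivations. Its target is a product of
matrix algebras whose sizes add up to $r$.

\subsection{Integrability}
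We put $\nu=\dim(\Der(kD)/\Gd)^E$.

\begin{thm}
\label{integrable}
A derivation $\delta$ of $B$ is integrable if and only if $\beta(\delta)$ is
integrable. In particular, $\dim\Out(B)=\dim\HH^1(B)-\nu$.
\end{thm}

\begin{proof}
Let $l=\dim\Der(B)$ and let $L\subset\Der(B)$ be the inverse image of $\Gd$
under $\beta$. By Theorem \ref{lie} and the exactness of $E$-invariants,
$\dim L=l-\nu$. By \eqref{tangent} and Lemma \ref{kD}(i), we have
$\Lie\Aut(B)\subset L$. It remains to prove that $\dim\Aut(B)\ge l-\nu$.

Write the completed local ring at the identity of the automorphism group
scheme of $B$ as $S/\Ga$, where $S=k[[X_1,\ldots,X_l]]$ has maximal ideal
$\Gn$ and $\Ga\subset\Gn^2$. By the Artin--Rees lemma,
$\Ga\cap\Gn^n\subset\Gn\Ga$ for some $n\ge2$. The kernel of
$$R''=S/(\Gn\Ga+\Gn^n)\to R=S/(\Ga+\Gn^n)$$
is then $I=\Ga/\Gn\Ga$. Let $\sigma$ be the tautological automorphism over
$R$. The obstruction to lifting it to $R''$ lies in $I\otimes\HH^2(B)$, and we
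view it as a linear map $o:I^*\to\HH^2(B)$.

Let $\mu\in I^*$ be non-zero. Then $o(\mu)$ is the obstruction class of
$\sigma$ for the small extension $R'=R''/\ker\mu\to R$, with $\mu(\iota)=1$.
This class is not zero. Indeed, a lift of $\sigma$ would give a homomorphism
$S/\Ga\to R'$ sending each $X_i$ into $X_i+k\iota$. Such a substitution sends
$f\in\Ga\subset\Gn^2$ to $\mu(f)\iota$, so it does not kill $\Ga$.

By Theorem \ref{lifting}, the linear map $\beta\circ o$ is injective. Its image
consists of $E$-invariant obstruction classes of $kD$, by \eqref{top} and
Proposition \ref{canonical}. Lemma \ref{kD}(ii) now gives $\dim I\le\nu$. So
$\Ga$ is generated by at most $\nu$ elements, and
$\dim\Aut(B)=\dim S/\Ga\ge l-\nu$.
\end{proof}

\begin{cor}
The automorphism group scheme of $B$ is smooth if and only if $\nu=0$. When
$D$ is homocyclic, this holds if and only if $C_D(E)=1$.
\end{cor}

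\begin{proof}
Smoothness means that all derivations are integrable. For $D$ homocyclic,
$\Der(kD)/\Gd\simeq\Hom(D,k)$.
\end{proof}

\subsection{Tori}
Recall that $r$ is the length of the $kE$-module $k\otimes_\BZ D$. We say that
a linear form on a graded algebra has degree $n$ if it vanishes on the
components of degree different from $n$.

\begin{thm}
\label{grading}
Let $B$ be a block of a finite group with an abelian defect group $D$. There
is a $\BZ^r$-grading on $B$ with the following properties.
\begin{itemize}
\item[(i)] Its Euler derivations $\delta_1,\ldots,\delta_r$ satisfy
$\beta(\delta_j)=\partial_j$.
\item[(ii)] The associated morphism $\BG_m^r\to\Out(B)$ has finite kernel, and
its image is a maximal torus. In particular, $\Out(B)$ has rank $r$.
\item[(iii)] The algebra $B$ has a homogeneous symmetrizing form. Its degree
$(n_1,\ldots,n_r)$ satisfies $n_j\equiv-\dim W_j\not\equiv0\pmod p$ for all
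$j$.
\end{itemize}
\end{thm}

\begin{proof}
(i) We first lift the $\partial_j$ to commuting toral derivations of $B$.
Suppose $\delta_1,\ldots,\delta_{j-1}$ have been constructed. By Theorem
\ref{lie}, there is $y\in\Der(B)$ with $\beta(y)=\partial_j$. The operators
$\ad\delta_1,\ldots,\ad\delta_{j-1}$ on $\Der(B)$ are simultaneously
diagonalizable, and $\partial_j$ commutes with the $\partial_i$. So we may
replace $y$ by its component in their common kernel. For $n$ large, the span of
the $y^{p^i}$ with $i\ge n$ has a basis of toral elements, and $\beta$ maps it
onto $k\partial_j$. Toral elements are mapped into $\BF_p\partial_j$. Hence one
of them is mapped to $\partial_j$, and we take it as $\delta_j$.

By Theorem \ref{integrable}, the $\delta_j$ lie in $\Lie\Aut(B)$. We use two
facts about a semisimple element of the Lie algebra of a linear algebraic
group. It is tangent to a torus, and the Lie algebra of its centralizer in the
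group is its centralizer in the Lie algebra \cite[11.8 and 9.1]{Bor}. Let $H$
be the identity component of the common centralizer of the $\delta_j$ in
$\Aut(B)$. The second fact, applied repeatedly, shows that $\delta_j\in\Lie H$.
By the first, $\delta_j$ is tangent to a maximal torus of $H$. As $H$ fixes
$\delta_j$, it is tangent to all of them.

Fix a maximal torus $T$ of $H$. The toral elements of $\Lie T$ are the
differentials of the cocharacters of $T$. Choose cocharacters with
differentials $\delta_1,\ldots,\delta_r$. They define a morphism
$\BG_m^r\to\Aut(B)$, that is, a $\BZ^r$-grading satisfying (i).

\smallskip
(ii) The classes of the $\delta_j$ in $\HH^1(B)$ are linearly independent and
tangent to the image of $\BG_m^r$ in $\Out(B)$. So this image has dimension
$r$. Conversely, let $T'$ be a torus in $\Out(B)$. Its Lie algebra is
commutative and consists of semisimple elements. By Theorems \ref{lie} and
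\ref{integrable}, it embeds into the target of \eqref{levi}. Hence
$\dim T'\le r$.

\smallskip
(iii) The linear forms on $B$ that vanish on commutators are the forms
$\omega_s:y\mapsto\omega(sy)$ with $s\in Z(B)$. They make up a graded vector
space, and $\omega_s$ is symmetrizing if and only if $s\notin J(Z(B))$. So one
of the homogeneous components of $\omega$ is a symmetrizing form $\omega_s$.
Let $(n_1,\ldots,n_r)$ be its degree. Then
$\omega_s\circ\delta_j=n_j\omega_s$, and \eqref{bv} gives
$$n_js=\dv(s\delta_j)=s\dv\delta_j-\delta_j(s).$$
Homogeneous elements of non-zero degree are nilpotent, so
$\delta_j(s)\in J(Z(B))$. Thus $\dv\delta_j\equiv n_j$ modulo $J(Z(B))$. By
Lemma \ref{div}, $\dv\partial_j\equiv n_j$ modulo $J(kD)$.

The same computation applies to the graded algebra $kD$. Its homogeneous
symmetrizing forms have the degree of its socle, whose $j$-th coordinate is
$(q-1)\dim W_j$ if $W_j\subset V_q$. Therefore $n_j\equiv-\dim W_j\pmod p$.
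Finally, $\dim W_j$ divides $|E|$, which is prime to $p$.
\end{proof}

\begin{cor}
Let $B$ be a block with a non-trivial abelian defect group and let $B'$ be its
Brauer correspondent.
\begin{itemize}
\item[(i)] There is a $\BZ$-grading on $B$ with a symmetrizing form of
non-zero degree. It is not graded Morita equivalent to the trivial grading.
\item[(ii)] The groups $\Out(B)$ and $\Out(B')$ have the same rank.
\item[(iii)] The quotients of $\HH^1(B)$ and $\HH^1(B')$ by their largest
$p$-nilpotent ideals are isomorphic restricted Lie algebras. In particular,
$\HH^1(B)$ is solvable if and only if $\HH^1(B')$ is solvable.
\end{itemize}
\end{cor}

\begin{proof}
We have $r\ge1$. For (i), take the first coordinate of the grading of Theorem
\ref{grading}. The corresponding cocharacter of $\Out(B)$ is non-trivial,
which gives the last assertion \cite[\S 5.3]{Rou2}. The blocks $B$ and $B'$
give the same pair $(D,E)$. So (ii) and (iii) follow from Theorems
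\ref{grading} and \ref{lie}, applied to both.
\end{proof}

\begin{rem}
By conjugacy of maximal tori, every cocharacter of $\Out(B)$ has a positive
multiple which is conjugate to one coming from $\BG_m^r$. So every
$\BZ$-grading on $B$ is obtained from that of Theorem \ref{grading} through a
homomorphism $\BZ^r\to\BZ$, up to rescaling the degrees and graded Morita
equivalence. This applies to the gradings transported from $B'$ in
\cite{Rou2}, whenever a stable equivalence of Morita type exists.
\end{rem}

\begin{question}
Is there a homomorphism $\BZ^r\to\BZ$ for which the resulting grading is
non-trivial and, up to graded Morita equivalence, concentrated in non-negative
degrees? This is the part of \cite[Question 6.12]{Rou2} that can now be stated
without assuming Brou\'e's conjecture.
\end{question}

\begin{thebibliography}{FaGeMa}

\bibitem[AlBr]{AlBr} J.~Alperin and M.~Brou\'e,
\emph{Local methods in block theory}, Ann. of Math. \textbf{110} (1979),
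143--157.

\bibitem[BeKeLi]{BeKeLi} D.~Benson, R.~Kessar and M.~Linckelmann,
\emph{On the BV structure of the Hochschild cohomology of finite group
algebras}, Pacific J. Math. \textbf{313} (2021), 1--44.

\bibitem[Bog]{Bog} D.~Bogdanic, \emph{Graded Brauer tree algebras},
J. Pure Appl. Algebra \textbf{214} (2010), 1534--1552.

\bibitem[Bor]{Bor} A.~Borel, \emph{Linear algebraic groups}, second edition,
Springer, 1991.

\bibitem[BrRu]{BrRu} B.~Briggs and L.~Rubio y Degrassi,
\emph{On the Lie algebra structure of integrable derivations},
Bull. London Math. Soc. \textbf{55} (2023).

\bibitem[Bro]{Bro} M.~Brou\'e,
\emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees},
Ast\'erisque \textbf{181--182} (1990), 61--92.

\bibitem[BruKl]{BruKl} J.~Brundan and A.~Kleshchev,
\emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras},
Invent. Math. \textbf{178} (2009), 451--484.

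\bibitem[ChRou]{ChRou} J.~Chuang and R.~Rouquier,
\emph{Derived equivalences for symmetric groups and
$\mathfrak{sl}_2$-categorification}, Ann. of Math. \textbf{167} (2008),
245--298.

\bibitem[EaLi]{EaLi} C.~W.~Eaton and M.~Livesey,
\emph{Morita equivalence classes of $2$-blocks with abelian defect groups of
rank $4$}, arXiv:2310.05734.

\bibitem[FaGeMa]{FaGeMa} D.~Farkas, C.~Geiss and E.~Marcos,
\emph{Smooth automorphism group schemes}, in Representations of algebras
(S\~ao Paulo, 1999), Dekker, 2002.

\bibitem[FlJaLe]{FlJaLe} P.~Fleischmann, I.~Janiszczak and W.~Lempken,
\emph{Finite groups have local non-Schur centralizers},
Manuscripta Math. \textbf{80} (1993), 213--224.

\bibitem[Ge]{Ge} M.~Gerstenhaber,
\emph{On the deformation of rings and algebras III},
Ann. of Math. \textbf{88} (1968), 1--34.

\bibitem[Go]{Go} D.~Gorenstein, \emph{Finite groups}, second edition,
Chelsea, 1980.

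\bibitem[HuiSa]{HuiSa} B.~Huisgen-Zimmermann and M.~Saor\'{\i}n,
\emph{Geometry of chain complexes and outer automorphisms under derived
equivalence}, Trans. Amer. Math. Soc. \textbf{353} (2001), 4757--4777.

\bibitem[KoKu]{KoKu} S.~Koshitani and B.~K\"ulshammer,
\emph{A splitting theorem for blocks}, Osaka J. Math. \textbf{33} (1996),
343--346.

\bibitem[Li1]{Li1} M.~Linckelmann,
\emph{Transfer in Hochschild cohomology of blocks of finite groups},
Algebr. Represent. Theory \textbf{2} (1999), 107--135.

\bibitem[Li2]{Li2} M.~Linckelmann,
\emph{Integrable derivations and stable equivalences of Morita type},
Proc. Edinb. Math. Soc. \textbf{61} (2018), 343--362.

\bibitem[Li3]{Li3} M.~Linckelmann,
\emph{The block theory of finite group algebras}, volumes I and II,
Cambridge University Press, 2018.

\bibitem[Rou1]{Rou1} R.~Rouquier,
\emph{Block theory via stable and Rickard equivalences}, in Modular
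representation theory of finite groups, de Gruyter, 2001, 101--146.

\bibitem[Rou2]{Rou2} R.~Rouquier,
\emph{Automorphismes, graduations et cat\'egories triangul\'ees},
J. Inst. Math. Jussieu \textbf{10} (2011), 713--751; arXiv:1008.1971.

\end{thebibliography}

\end{document}
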